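# Finite-dimensional attractors are governed by Lipschitz ordinary differential equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flow on the global attractor of the two-dimensional Navier–Stokes equations is topologically conjugate, with no change of time, to the flow of a globally Lipschitz ODE in $\mathbb R^N$ on its set of bounded solutions. The velocity field is a Lipschitz function of the $N$ variables. The same holds for general semilinear parabolic equations with backward uniqueness. No spectral gap and no bound on the Assouad dimension is assumed.

## 1. Introduction

Many dissipative PDEs have a global attractor $\mathcal A$ of finite box-counting dimension. Is the *dynamics* on $\mathcal A$ also finite-dimensional? That is, is it reproduced by an ODE in some $\mathbb R^N$ with unique solutions? The question goes back to Eden, Foias, Nicolaenko and Temam [EFNT], and it is the motivation for Robinson's log-Lipschitz embedding theorem [R].

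### Previous results

* An inertial manifold gives a Lipschitz ODE. Known constructions need a spectral gap [FST] or special structure [MS, Ku], and existence is open for the 2D Navier–Stokes equations. Romanov [Ro] gave criteria for a Lipschitz conjugacy to a Lipschitz ODE. They are not known to hold for Navier–Stokes. See the survey [Z].
* Generic linear projections of $\mathcal A$ are injective, with Hölder inverse [M, HK]. They give an ODE with a Hölder vector field, for which uniqueness is not guaranteed [EFNT].
* Suppose $\mathcal A-\mathcal A$ has finite Assouad dimension and the vector field is Lipschitz on $\mathcal A$. Then there is a log-Lipschitz ODE [R, PRS]. There is no general method for verifying these hypotheses.
* Fukano [F] recently characterised the spaces with almost bi-Lipschitz Euclidean embeddings. But Eden, Kalantarov and Zelik [EKZ] constructed smooth parabolic equations whose attractors lie in no finite-dimensional log-Lipschitz manifold, so this route cannot work in general.
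* In view of this obstruction, Robinson and Sánchez-Gabites [RS] turned to discrete time. They realised the time-one map on a general attractor by a homeomorphism of $\mathbb R^N$.

### New results

We write flows as $x\mapsto x_t$. For a function $\Phi$, put $\dot\Phi(x)=\frac{d}{dt}\Phi(x_t)|_{t=0}$. When a pair $x,y$ is understood, put $\Delta\Phi=\Phi(x)-\Phi(y)$.

**Theorem A.** *Let $E$ be a real Banach space. Let $\mathcal A\subset E$ be a compact set of finite upper box dimension, carrying a continuous flow. Assume:*

* **(H1)** *The map $(t,x)\mapsto x_t$ is Lipschitz on $[0,1]\times\mathcal A$.*
* **(H2)** *There is a family $\mathcal T\subset E^*$, separating the points of $E$, such that $\dot\ell$ exists and is Lipschitz on $\mathcal A$ for each $\ell\in\mathcal T$.*
* **(H3)** *The time-one map extends to a $C^1$ map $S$ near $\mathcal A$. For some $\vartheta<1$, each $DS(a)$, $a\in\mathcal A$, is a compact operator plus an operator of norm at most $\vartheta$.*

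*Then there are $N$, a globally Lipschitz $G:\mathbb R^N\to\mathbb R^N$, and a continuous injection $F:\mathcal A\to\mathbb R^N$ such that:*

1. *the solutions of $\dot z=G(z)$ that are bounded on $\mathbb R$ are exactly the curves $t\mapsto F(x_t)$, $x\in\mathcal A$;*
2. *$\|x-y\|\le C|F(x)-F(y)|$ for all $x,y\in\mathcal A$.*

*If $\mathcal A$ is the global attractor of a semiflow on a Banach space, there is also a locally Lipschitz field, equal to $G$ on $F(\mathcal A)$, whose global attractor lies in any prescribed neighbourhood of $F(\mathcal A)$.*

Hypothesis (H2) expresses the weak formulation of a PDE. Hypothesis (H3) is Mañé's condition, which already implies finite box dimension [M].

**Corollary B.** *Theorem A applies to:*

1. *every compact invariant set in $E^\alpha$ of $\dot u+Au=\mathcal R(u)$ on which backward uniqueness holds, where $A$ is sectorial with compact resolvent on a Banach space $E^0$, $E^\alpha$ is a fractional power space with $0\le\alpha<1$, and $\mathcal R\in C^2(E^\alpha,E^0)$;*
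2. *the global attractor of the 2D Navier–Stokes equations, on a torus (zero mean) or a smooth bounded domain (no slip), for every positive viscosity and every time-independent force in $L^2$.*

In general $F$ cannot be Hölder continuous. Indeed, part 1 covers the examples of [EKZ, Theorem 2.1], where two distinct trajectories approach each other like $e^{-ct^2}$. Distinct solutions of a Lipschitz ODE approach at most exponentially.

We do not construct an inertial manifold, and we do not estimate $N$. We also do not decide whether $F(\mathcal A)$ itself can be made attracting; the analogous question is left open in [PRS, RS].

Theorem A follows from a statement about metric spaces.

**Theorem C.** *Let $(X,d)$ be a compact metric space of finite upper box dimension with a continuous flow. Let $f:X\to\mathbb R^k$ be such that $f$ and $\dot f$ are Lipschitz, and put $v=|\dot f|$. Assume:*

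* **(M1)** *$d(x_t,y_t)\le e^{L|t|}d(x,y)$ for all $t$;*
* **(M2)** *$d(x_t,x)\le C|t|v(x)$ for $|t|\le1$;*
* **(M3)** *$d(x,y)\le C|f(x)-f(y)|+Cv(x)^{24}$.*

*Then there is a continuous $F:X\to\mathbb R^N$, continuously differentiable along the flow, such that*
$$d(x,y)+|\dot F(x)-\dot F(y)|\le C|F(x)-F(y)|\qquad(x,y\in X).\tag{1}$$

Condition (M3) is automatic if $v$ never vanishes.

### Method

At each scale $r$ we label the points of a family of cross-sections by a Lipschitz function. It is chosen to take only boundedly many values, up to a small error, along any orbit segment of duration comparable to $\log(1/r)$. We then sum the past labels, and the future labels, with exponential weights. These sums solve linear ODEs driven by the current labels.

Because the labels take few values, the difference between two orbits cannot cancel for all of a fixed finite set of weights. The sums therefore control their own driving terms, which is (1) at one scale. Finally we superpose the scales.

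Several ingredients adapt known ideas: families of cross-sections [BW], partitions with random radii [CKR], boundaries that orbits rarely visit [L], separate treatment of periodic points [Kr], exponential filters [KK], and Assouad's grouping of scales into residue classes [A].

Sections 2–5 prove Theorem C. Section 6 proves Theorem A and Corollary B.

## 2. Preliminaries

The constants $C,c>0$ may change from line to line. They never depend on points, times or the scale $r$.

An *$s$-net* of a set is a maximal $s$-separated subset. Fix an integer $D$ larger than the upper box dimension of $X$. For small $s$, an $s$-net of any subset of $X$ has at most $s^{-D}$ points. In $X\times X$, with the maximum metric, the bound is $s^{-2D}$.

Slowing time by a constant factor affects only the constants in Theorem C. So we may assume
$$d(x_t,y_t)\le e^{|t|}d(x,y),\qquad v(x_t)\le e^{|t|}v(x)\qquad(t\in\mathbb R),\tag{2}$$
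$$d(x_t,x)\le C|t|v(x),\qquad |\dot f(x_t)-\dot f(x)|\le |t|v(x)/20\qquad(|t|\le2).\tag{3}$$
The second inequality in (2) follows by iterating the second in (3).

For $v(p)>0$, put $h_p(y)=\langle f(y)-f(p),\dot f(p)\rangle/v(p)^2$. Choose $c_0$ so that $d(y,p)\le c_0v(p)$ implies $|\dot f(y)-\dot f(p)|\le v(p)/10$. For such $y$, (3) gives
$$\tfrac{d}{dt}h_p(y_t)\ge\tfrac12\qquad(|t|\le2).\tag{4}$$
If also $|h_p(y)|\le1$, then $h_p(y_s)=0$ for some $|s|\le2|h_p(y)|$.

**Lemma 1 (sections).** *There are finitely many triples $\Sigma_1\subset\Sigma_2\subset\Sigma_3\subset\{v>0\}$ with these properties.*

* **(S1)** *The times at which an orbit meets a given $\Sigma_3$ are at least $1$ apart.*
* **(S2)** *If $a\in\{1,2\}$, $x\in\Sigma_a$ and $d(x,y)\le cv(x)$, there is $|s|<1$ with $y_s\in\Sigma_{a+1}$ and $v(x)|s|+d(x,y_s)\le Cd(x,y)$.*
* **(S3)** *If $v(x)>0$, then $x_s\in\Sigma_1$ for some triple and some $|s|\le\frac12$.*

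*Proof.* Fix a small $\eta>0$. Let $\mathcal P\subset\{v>0\}$ be maximal subject to $d(p,p')\ge\eta^2\min(v(p),v(p'))$ for $p\ne p'$. Put
$$\Sigma_a(p)=\{y:h_p(y)=0,\ d(y,p)\le a\eta v(p)\}.$$
By (3) and (4), each of these triples satisfies (S1) and (S2), with uniform constants. Every $x$ with $v(x)>0$ lies within $\eta^2v(p)$ of some $p\in\mathcal P$. Hence $x_s\in\Sigma_1(p)$ for some $|s|\le C\eta^2$.

Join $p\neq p'$ if an orbit segment of duration at most $1$ meets both $\Sigma_3(p)$ and $\Sigma_3(p')$. The neighbours of $p$ have speed $v$ comparable to $v(p)$, lie within $Cv(p)$ of $p$, and are $cv(p)$-separated.

If $v(p)$ is small, (M3) shows that their $f$-images are $cv(p)$-separated in a Euclidean ball of radius $Cv(p)$. So their number is bounded. If $v(p)$ is not small, their number is bounded by compactness.

The graph thus has bounded degree and can be properly coloured with finitely many colours. For each colour, let $\Sigma_a$ be the union of the corresponding sets $\Sigma_a(p)$. ∎

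For a given triple, a *passage* of $x$ is a time $t$ with $x_t\in\Sigma_3$. If $y\in\Sigma_3$ in (S2), then (S1) forces $s=0$.

**Lemma 2 (random radii).** *Let $s$ be small, $\theta=s^{10D}$, and $\mathcal N$ a $\theta^2$-net of $X$. Let $|I|\le s^{-2D}$. For $i\in I$ and $z\in\mathcal N$, let $\Theta_i(z)$ be a set of at most $1/s$ real numbers. Then there are $R_i\in[s,2s]$ such that, for each $z\in\mathcal N$, fewer than $5D$ indices satisfy $\operatorname{dist}(R_i,\Theta_i(z))\le2\theta$.*

*Proof.* Choose the $R_i$ independently and uniformly. For fixed $z$, the events in question are independent, and their probabilities sum to at most $4\theta s^{-2-2D}\le\theta^{1/2}$. So at least $5D$ of them occur with probability at most $\theta^{5D/2}$. There are at most $\theta^{-2D}$ points $z$. ∎

**Lemma 3 (no simultaneous cancellation).** *Given $n$, every sufficiently large integer $\mu_0$ has the following property. Let $t$ range over a finite $1$-separated subset of $\mathbb R$, and let the real numbers $a_t$ take at most $n$ distinct values. Then, for some integer $\mu\in[\mu_0,2\mu_0]$,*
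$$\Big|\sum_t a_te^{-\mu t}\Big|\ge\tfrac12\max_t|a_t|e^{-\mu t}.$$

*Proof.* For each nonzero value, call the term where it first occurs a *leader*. The moduli of two given leaders are within a factor $8n$ of each other for at most $2\log(8n)+1$ integers $\mu$. So if $\mu_0$ is large, we can choose $\mu$ for which the largest leader, of modulus $M$, exceeds every other by a factor $8n$.

The other leaders then total at most $M/8$. The remaining terms total at most $\frac98M/(e^\mu-1)\le M/4$. Finally, $M$ is the maximum on the right-hand side. ∎

**Choice of constants.** Put $K=4(10D)^6$, and fix an integer $q$ with $2^q\ge4K$. Set
$$\beta=2^{-q}/12,\qquad Q=1/\beta,\qquad J_0=5D(2Q+1),\qquad J=J_0+2^{5D}.$$
Choose $\mu_0\ge10Q$ as in Lemma 3 with $n=J^2+1$. For small $r>0$, let $T=(\beta/\mu_0)\log(1/r)$. Thus
$$e^{-\mu_0T}=r^\beta,\qquad e^{-\mu_0QT}=r,\qquad e^{10QT}\le r^{-\beta}.\tag{5}$$
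The *window* is the interval $[-QT,QT]$. A pair $(x,y)$ is *$r$-admissible* if
$$v(x),v(y)\ge r^\beta,\qquad d(x,y)\le r^{8\beta},\qquad d(x,y_s),\,d(x_s,y)\ge r\quad(|s|\le1).$$

## 3. Labels that take few values

**Proposition 4.** *There is $m$ such that, for all small $r$, one can choose for each triple a map $\phi:\Sigma_3\to[0,1]^m$ with these properties.*

* **(C1)** *$\phi$ is $r^{-K}$-Lipschitz and vanishes outside $\Sigma^*=\Sigma_2\cap\{v\ge r^{2\beta}\}$.*
* **(C2)** *For each $x\in X$, as $t$ runs over the passages in the window, each coordinate of $\phi(x_t)$ stays within $r$ of a set of at most $J$ numbers.*
* **(C3)** *If $(x,y)$ is $r$-admissible, then for some triple there are passages $t$ of $x$ and $t'$ of $y$ with*
$$|t|\le2T,\qquad |t-t'|\le\tfrac14,\qquad|\phi(x_t)-\phi(y_{t'})|\ge r^\beta.$$

*Proof.* We first record a consequence of (S2), (2) and (5). Suppose that $|t|\le QT$, that $x_t\in\Sigma_a$ with $a\le2$, that $v(x_t)\ge r^{2\beta}$, and that $d(x,y)\le r^{8\beta}$. Then there is $t'$ with
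$$y_{t'}\in\Sigma_{a+1},\qquad|t-t'|\le\tfrac1{20},\qquad d(x_t,y_{t'})\le r^{-\beta}d(x,y).\tag{6}$$
If the pair is admissible, then also
$$d(x_t,y_{t'})\ge e^{-|t|}d(x,y_{t'-t})\ge r^{1+\beta}.\tag{7}$$

Define scales $\epsilon_0=r^2$ and $\epsilon_{j+1}=\epsilon_j^{10D}$, so that $\epsilon_6^{-2}=r^{-K}$. Let $B_{R,\theta}$ be the function equal to $1$ on $(-\infty,R]$, equal to $0$ on $[R+\theta,\infty)$, and affine in between.

We measure near-periodicity by
$$\omega(x)=\min_{1\le t\le T}d(x_t,x).$$
This function is $2e^T$-Lipschitz, and $\omega(x_t)\le e^{|t|}\omega(x)$.

For each triple, let $\Gamma=\Sigma_1\cap\{v\ge2r^{2\beta}\}$. Let $\Gamma^+$ consist of the points of $\Sigma_3$ within $3\epsilon_0$ of $\Gamma$. By (S1) and (S2), every point of $\Sigma_3$ within $4\epsilon_0$ of $\Gamma$ lies in $\Sigma^*$.

**Step 1: labels away from periodic orbits.** Let $\{p_i\}_{i\ge1}$ be an $\epsilon_5$-net of $\Gamma^+\cap\{\omega\ge\epsilon_4\}$. Apply Lemma 2 with $s=\epsilon_5$ and
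$$\Theta_i(z)=\{d(z_t,p_i):t\text{ is a passage of }z,\ |t|\le QT+1\}.$$
On $\Sigma_3$ define $b_i=B_{R_i,\epsilon_6}(d(\cdot,p_i))$ and
$$\phi^0=\sum_i\xi_i\,b_i\prod_{j<i}(1-b_j),\qquad \psi=\prod_{i:\,\omega(p_i)\ge\epsilon_3}(1-b_i).$$
The labels $\xi_i\in\{0,1\}^{m_0}$ are chosen in Step 4, with $m_0$ independent of $r$. The Lipschitz bound for $\omega$ gives
$$\psi=1\ \text{ where }\omega\le\epsilon_3/2,\qquad\psi=0\ \text{ on }\Gamma^+\cap\{\omega\ge2\epsilon_3\}.\tag{8}$$

If $b_i(z)>0$, then $d(z,p_i)\le3\epsilon_5$, so $z\in\Sigma^*$ and $\omega(z)\ge\epsilon_4/2>6\epsilon_5$. Consequently, *two passages of one orbit at which the same $b_i$ is positive are more than $T$ apart.*

Call a passage $t$ of $x$ *exceptional* if $0<b_i(x_t)<1$ for some $i$. Choose $z$ in the net of Lemma 2 with $d(x,z)\le\epsilon_6^2$. If $i$ makes a passage in the window exceptional, then (6), applied to $x$ and $z$, gives $\operatorname{dist}(R_i,\Theta_i(z))\le2\epsilon_6$.

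Fewer than $5D$ indices do this, and each does so at most $2Q+1$ times. So *every $x$ has at most $J_0$ exceptional passages in the window.* At all other passages, $\psi$ and the coordinates of $\phi^0$ lie in $\{0,1\}$.

**Step 2: labels near periodic orbits.** Let $\{w_i\}$ be an $\epsilon_1$-net of $\Gamma$. The functions
$$u_i(x)=\min_{0\le t\le T}d(x_t,w_i)$$
are $e^T$-Lipschitz on $X$. Apply Lemma 2 with $s=\epsilon_1$, indices $(i,l)$ for $1\le l\le10D$, and $\Theta_{il}(z)=\{u_i(z)\}$. Put
$$b_{il}=B_{R_{il},\epsilon_2}(u_i),\qquad\chi_{il}=b_{il}\prod_{j<i}(1-b_{jl}).$$

Suppose $\omega(x)\le\epsilon_3/r$. Then for some $\tau\in[1,T]$ we have $d(x_{t+\tau},x_t)\le e^{|t|}\epsilon_3/r$ for all $t$. For $t$ in the window, any time in $[t,t+T]$ can be moved into $[0,T]$ by $O(T)$ shifts of $\pm\tau$, and conversely. By (5), it follows that $|u_i(x_t)-u_i(x)|\le\epsilon_3/r^2$. Comparing $x$ with a point of the $\epsilon_2^2$-net in Lemma 2 now gives the following.

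> **(P)** If $\omega(x)\le\epsilon_3/r$, then the functions $t\mapsto b_{il}(x_t)$ are identically $0$ or identically $1$ on the window, with fewer than $5D$ exceptions $(i,l)$. The exceptions stay within $r^2$ of $b_{il}(x)$.

Next we mark positions along such orbits. Consider the $O(T)$ numbers $d((w_i)_t,w_i)$, where $t$ is a passage of $w_i$ with $|t|\le T+1$. Choose $R_i'\in[\epsilon_0,2\epsilon_0]$ at distance more than $2\epsilon_0^2$ from all of them. On $\Sigma_3$ put $\nu_i=B_{R_i',\epsilon_0^2}(d(\cdot,w_i))$. This function vanishes outside $\Gamma^+$. We claim that
$$z\in\Sigma_3,\quad b_{il}(z)>0\quad\Longrightarrow\quad\nu_i(z)\in\{0,1\}.\tag{9}$$

Indeed, suppose also that $\nu_i(z)>0$, so $z\in\Sigma^*$. Since $u_i(z)\le3\epsilon_1$, we have $d(z,(w_i)_{-t})\le3e^T\epsilon_1$ for some $t\in[0,T]$. By (S2), some passage of $w_i$ in $[-T-1,T+1]$ occurs at a point within $Ce^T\epsilon_1\le\epsilon_0^2$ of $z$. Hence $|d(z,w_i)-R_i'|>\epsilon_0^2$, which proves (9).

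The number of points $w_i$ is at most a fixed power of $1/r$. So, with $m_1$ independent of $r$, we can choose $\zeta_i\in[0,1]^{m_1}$ at distance at least $r^\beta$ from each other and from $0$. Define
$$\phi^l=\psi\sum_i\chi_{il}\,\nu_i\,\zeta_i,\qquad\phi=(\phi^0,\phi^1,\dots,\phi^{10D}).$$

**Step 3: proof of (C1) and (C2).** The assertion about the support has been checked above. Each coordinate of $\phi$ is a sum of at most $\epsilon_5^{-D}$ products. Each product has at most $3\epsilon_5^{-D}$ factors, all $[0,1]$-valued and $\epsilon_6^{-1}$-Lipschitz. So, for every choice of labels,
$$\operatorname{Lip}\phi\le C\epsilon_6^{-6/5}\le\epsilon_6^{-2}.$$

Step 1 gives (C2) for $\phi^0$. Let $l\ge1$, and suppose $\phi^l$ is nonzero at some passage of $x$ in the window. By (8), $\omega<2\epsilon_3$ there. Hence $\omega(x)\le\epsilon_3/r$, and (P) applies.

Therefore at most $5D$ indices $i$ have $\chi_{il}(x_t)\not\equiv0$ on the window, and $|\chi_{il}(x_t)-\chi_{il}(x)|\le5Dr^2$. By (9), at a nonexceptional passage $\phi^l(x_t)$ is within $Cr^2\le r$ of $\sum_{i\in I}\chi_{il}(x)\zeta_i$ for some subset $I$ of these indices. There are at most $2^{5D}$ subsets and $J_0$ exceptional passages. This proves (C2).

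**Step 4: proof of (C3) when $\max(\omega(x),\omega(y))\ge r\epsilon_3$.** By symmetry, suppose $\omega(x)\ge r\epsilon_3$. For $0\le t\le T$ we have $\omega(x_t)\ge\epsilon_4$ and $v(x_t)\ge2r^{2\beta}$. By (S3), for some triple there are at least $cT$ times $t\in[0,T]$ with $x_t\in\Gamma$.

Match each with a passage $t'$ of $y$ using (6). Discard the at most $2J_0$ pairs in which $t$ or $t'$ is exceptional. For the remaining pairs,
$$\phi^0(x_t)=\xi_{i(t)},\qquad\phi^0(y_{t'})=\xi_{j(t)},$$
where $i(t)\ge1$, $j(t)\ge0$, and $\xi_0=0$. These indices do not depend on the labels. The $i(t)$ are distinct by Step 1, and $j(t)\ne i(t)$ by (7). So the graph with edges $\{i(t),j(t)\}$ contains a forest with at least $cT$ edges.

Choose all the labels $\xi_i$, $i\ge1$, independently and uniformly. The probability that they agree across every edge of this forest is at most $2^{-cm_0T}=r^{c'm_0}$, where $c'>0$ does not depend on $m_0$.

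Now take an $\epsilon_6^3$-net of the set of admissible pairs with $\omega(x)\ge r\epsilon_3$. It has at most $r^{-3KD}$ elements. Fix $m_0>3KD/c'$. Then some choice of labels gives every pair in the net matched passages with $|\phi^0(x_t)-\phi^0(y_{t'})|\ge1$.

For any other pair, take a nearby pair in the net and transfer both passages by (6). Each value of $\phi^0$ changes by at most $\epsilon_6^{-2}r^{-\beta}\epsilon_6^3<\frac14$. The new passage times differ by at most $3/20$. This gives (C3).

**Step 5: proof of (C3) when $\omega(x),\omega(y)<r\epsilon_3$.** By (8), $\psi=1$ at all passages of $x$ and $y$ in the window. By (S3), choose a triple such that $x_t\in\Gamma$ for some $t\in[0,1]$. Then $u_i(x)\le\epsilon_1$ for some $i$.

There are $10D$ values of $l$. By (P), for one of them every $b_{il}$ is identically $0$ or $1$ on the window of $x$, and likewise for $y$. Let $i$ be the first index with $b_{il}(x)=1$. Then $\chi_{il}(x_t)=1$ throughout the window.

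Since $u_i(x)\le3\epsilon_1$, (S2) gives a passage $t\in[-1,T+1]$ with $d(x_t,w_i)\le C\epsilon_1$. Thus $x_t\in\Sigma^*$ and $\phi^l(x_t)=\zeta_i$. Take $t'$ from (6). By (7), $\nu_i(y_{t'})=0$. By (9), $\phi^l(y_{t'})$ is therefore $0$ or $\zeta_j$ with $j\ne i$. This proves (C3). ∎

## 4. An approximate ODE at one scale

Fix a smooth $\kappa:\mathbb R\to[0,1]$ with $\kappa=0$ on $(-\infty,-1]$ and $\kappa=1$ on $[0,\infty)$. Put $k_\mu(t)=\kappa(t)e^{-\mu t}$. For each triple and each integer $\mu\in[\mu_0,2\mu_0]$, define
$$Z_\mu^\pm(x)=\sum_{t\text{ passage of }x}k_\mu(\pm t)\,\phi(x_t).$$
Let $Z=Z_r$ be the vector of all these sums. Its dimension does not depend on $r$. Moving along the flow only translates the kernels, so $Z$ is smooth along orbits.

**Proposition 5.** *For all small $r$ and all $x,y\in X$, with $\rho=d(x,y)$:*

* **(Z1)** $|Z(x)|+|\dot Z(x)|+|\ddot Z(x)|\le C\min(1,r^{-2\beta}v(x))^{48}$;
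* **(Z2)** $|\Delta Z|+|\Delta\dot Z|\le Cr^{-K}\rho$;
* **(Z3)** $|\Delta\dot Z|\le C(|\Delta Z|+r+r^{-2\beta}\rho)$;
* **(Z4)** $|\Delta Z|\ge r^{6\beta}$ *if $(x,y)$ is $r$-admissible.*

*Proof.* If $\phi(x_t)\ne0$, then (C1) and (2) give $e^{-|t|}\le r^{-2\beta}v(x)$. Since $\mu_0\ge49$, (Z1) follows from (S1).

Assume $\rho>0$. Call passages $t$ of $x$ and $t'$ of $y$ *partners* if $|t-t'|\le\frac14$. By (S1), partners are unique. Define $H$ by $e^H\rho=cr^{2\beta}$, with $c$ small. By (S2), every passage $t$ of $x$ with $|t|\le H$ and $\phi(x_t)\ne0$ has a partner, and
$$|t-t'|\le Cr^{-2\beta}e^{|t|}\rho,\qquad d(x_t,y_{t'})\le Ce^{|t|}\rho.\tag{10}$$
The same holds with $x$ and $y$ exchanged.

Let $\Pi$ be the set of passages $t$ of $x$ with $|t|\le H-1$ that have partners. For $t\in\Pi$ put $a_t=\phi(x_t)-\phi(y_{t'})$. For any kernel with $|k(t)|+|k'(t)|\le Ce^{-2|t|}$,
$$\sum_t k(t)\phi(x_t)-\sum_{t'}k(t')\phi(y_{t'})=\sum_{t\in\Pi}k(t)a_t+O(r^{-2\beta}\rho).\tag{11}$$
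Indeed, (10) bounds the cost of replacing $k(t')$ by $k(t)$. The omitted nonzero terms occur at times of modulus greater than $H-2$, so they total $O(e^{-H})$. This last bound also holds when $H$ is negative.

By (10) and (C1), $|a_t|\le Cr^{-K}e^{|t|}\rho$. So (11) gives (Z2).

The main estimate is
$$e^{-2\mu_0|t|}|a_t|\le C(|\Delta Z|+r+r^{-2\beta}\rho)\qquad(t\in\Pi,\ |t|\le QT-1).\tag{12}$$
To prove it, work with one coordinate. By (C2) for $x$ and for $y$, the numbers $a_t$ in this range are within $2r$ of numbers $\tilde a_t$ taking at most $J^2$ values. By (5) and (11), for every $\mu$,
$$\Delta Z^+_\mu=\sum_{t\in\Pi\cap(-1,\,QT-1]}\kappa(t)\tilde a_te^{-\mu t}+O(r+r^{-2\beta}\rho).$$
At most one passage lies in $(-1,0)$. So the coefficients $\kappa(t)\tilde a_t$ take at most $J^2+1$ values, and Lemma 3 gives (12) for $t\ge0$. Using $Z^-_\mu$ gives it for $t\le0$.

Differentiation gives
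$$\dot Z^\pm_\mu(x)=\pm\mu Z^\pm_\mu(x)\mp\sum_t\kappa'(\pm t)e^{\mp\mu t}\phi(x_t).$$
The last kernel is supported in $[-1,1]$. Hence (11) and (12) give (Z3).

For an admissible pair, $e^H\ge cr^{-6\beta}$, so $H-1\ge2T$. The passage in (C3) therefore belongs to $\Pi$. By (12) and (5),
$$r^{5\beta}\le C(|\Delta Z|+r+r^{6\beta}),$$
which gives (Z4) for small $r$. ∎

## 5. Proof of Theorem C

Fix a small $r_0$ and let $r_j=r_0^{2^j}$ for $j\ge0$. Define
$$\Phi_i=\sum_{j\equiv i\ (\mathrm{mod}\ q+1)}r_j^{3\beta}Z_{r_j},\qquad F=(f,\Phi_0,\dots,\Phi_q).$$
By (Z1), these series and their first two flow derivatives converge uniformly and are bounded by $Cv$. By (Z2), $F$ and $\dot F$ are continuous. Moreover $|\dot F|\le Cv$, and for $|s|\le1$,
$$d(y_s,y)+|F(y_s)-F(y)|+|\dot F(y_s)-\dot F(y)|\le C|s|v(y).\tag{13}$$
We first prove (1) when $\rho=d(x,y)$ is sufficiently small. Fix a small $c_1>0$.

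**Pairs with $\rho\ge c_1v(x)$.** For small $\rho$, the last term in (M3) is at most $\rho/2$. Thus $\rho\le C|\Delta f|$. Also $|\Delta\dot F|\le C(v(x)+v(y))\le C\rho$. This proves (1).

**Pairs with $\rho<c_1v(x)$.** By (4), there is $s$ with $h_x(y_s)=0$ and $|s|v(x)\le2|\Delta f|$. By (13), replacing $y$ by $y_s$ changes each quantity in (1) by at most $C|\Delta f|$. So it suffices to prove (1) for the new pair.

We may thus assume that $h_x(y)=0$ and $0<\rho\le c_0v(x)$, with $\rho$ still small. In particular, $v(y)$ is comparable to $v(x)$. For $|s|\le1$, (4) gives $|s|v(x)\le Cd(x,y_s)$. Hence
$$\rho\le d(x,y_s)+C|s|v(x)\le Cd(x,y_s).$$
By (2), also $\rho\le Cd(x_s,y)$.

For a small fixed $c_2>0$, choose $n$ so that $r=r_n$ satisfies
$$r\le c_2\min(\rho,v(x)^{1/\beta})<r^{1/2}.$$
The index $n$ is large when $\rho$ is small. The pair is $r$-admissible unless $\rho>r^{8\beta}$. Furthermore, one of the following holds:
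$$\text{(a)}\quad\rho\le Cr^{1/2};\qquad\qquad\text{(b)}\quad v(x),v(y)\le Cr^{\beta/2}.$$
In either case, using (M3) for (b),
$$\rho\le C|\Delta f|+Cr^{12\beta}.\tag{14}$$

We split the scales into three groups.

* **Fine scales, $j\ge n+2$.** By (Z1), their total contribution to $\Delta F$ and $\Delta\dot F$ is $O(r^{12\beta})$.
* **Coarse scales, $j\le n-q$.** Here $r_j\ge r^{2^{-q}}=r^{12\beta}$. In case (a), $r_j^{-K}\rho\le Cr^{1/4}$, and we use (Z2). In case (b), $r_j^{-2\beta}v\le Cr^{\beta/4}$ at both points, and we use (Z1). Since $\sum r_j^{3\beta}<\infty$, the total contribution is again $O(r^{12\beta})$.
* **Middle scales, $n-q<j\le n+1$.** These $q+1$ scales occupy different blocks $\Phi_i$, so they cannot cancel each other. Each has $r_j\le r^{12\beta}$.

Put
$$V=|\Delta f|+\sum_{n-q<j\le n+1}r_j^{3\beta}|\Delta Z_{r_j}|.$$
Use these three observations, (Z3) for the middle scales, the bound $|\Delta\dot f|\le C\rho$, and (14). They give
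$$\rho+|\Delta\dot F|\le CV+Cr^{12\beta},\qquad V\le C|\Delta F|+Cr^{12\beta}.\tag{15}$$

If the pair is admissible, (Z4) gives $V\ge r^{9\beta}$. Otherwise $\rho>r^{8\beta}$, and (14) gives the same bound. So for small $r$ the error terms in (15) can be absorbed, which proves (1).

**Distant pairs.** We have proved (1) for $d(x,y)<\delta$, for some $\delta>0$. Append to $F$ the functions
$$x\mapsto\frac1\tau\int_0^\tau d(x_t,z)\,dt,$$
where $z$ runs over a $\delta/4$-net of $X$, and $\tau$ is so small that $d(x_t,x)\le\delta/8$ for $0\le t\le\tau$. Their flow derivatives are Lipschitz, so (1) persists for close pairs. If $d(x,y)\ge\delta$, one of them separates $x$ and $y$ by at least $\delta/4$. The left side of (1) is bounded, so (1) now holds for all pairs. ∎

## 6. Proof of Theorem A and Corollary B

The flow on $\mathcal A$ need not be Lipschitz backward in time. We construct a metric and a map $f$, both depending on the history of a point, to which Theorem C applies.

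### 6.1. History and speed

Fix $\lambda>0$ with $\vartheta<e^{-49\lambda}$, and put
$$d_0(x,y)=\sup_{t\le0}e^{\lambda t}\|x_t-y_t\|.$$
By (H1), for every $n\ge0$,
$$\|x-y\|\le d_0(x,y)\le Ce^{-\lambda n}+Ce^{Cn}\|x_{-n}-y_{-n}\|.$$
So $d_0$ induces the norm topology on $\mathcal A$. Covering $\mathcal A$ by norm balls of radius $e^{-(C+\lambda)n}$ and flowing for time $n$ shows that $d_0$ has finite upper box dimension. Also
$$d_0(x_t,y_t)\le Ce^{C|t|}d_0(x,y),\qquad d_0(x_h,x)\le C|h|.$$

Define
$$\gamma(x)=\max_{0\le t\le1}\|x_t-x\|,\qquad\sigma(x)=\int_{-\infty}^0e^{2\lambda t}\gamma(x_t)\,dt.$$
The function $\gamma$ is norm-Lipschitz, so $\sigma$ is $d_0$-Lipschitz. Since $\gamma(x_t)\le C\gamma(x)$ for $0\le t\le1$, we have $\gamma\le C\sigma$.

The identity $\dot\sigma=\gamma-2\lambda\sigma$ then gives $\sigma(x_t)\le e^{C|t|}\sigma(x)$ for all $t$. For $t\ge0$ it also gives $\sigma(x_{-t})\le e^{2\lambda t}\sigma(x)$. Summing over unit time intervals,
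$$\|x_{-n}-x\|\le Ce^{2\lambda n}\sigma(x)\qquad(n\in\mathbb N).\tag{16}$$

**Lemma 6.** *There is a linear map $P$, with finitely many coordinates from $\mathcal T$, such that for all $x,y\in\mathcal A$,*
$$\|x-y\|\le C|P(x-y)|+C(\sigma(x)+\sigma(y))^{24}d_0(x,y).\tag{17}$$

*Proof.* We use a local form of the standard cone argument. Fix $a\in\mathcal A$ and let $\mathcal L=DS(a)$. Its spectrum outside the disc of radius $\vartheta$ consists of isolated eigenvalues of finite multiplicity. Choose $\vartheta<\alpha_1<\alpha_2<e^{-49\lambda}$ so that no spectral value has modulus in $[\alpha_1,\alpha_2]$.

There is then an invariant splitting $E=E^+\oplus E^-$ with $\dim E^+<\infty$. There are equivalent norms with $|\mathcal Lw|\ge\alpha_2|w|$ on $E^+$ and $|\mathcal Lw|\le\alpha_1|w|$ on $E^-$.

Choose $P_a$, with finitely many coordinates from $\mathcal T$, injective on $E^+$. After multiplying the norm on $E^-$ by a large constant, we have $\|w\|\le C|P_aw|$ on the cone $\mathcal C=\{|w^-|\le|w^+|\}$. Put $|w|=\max(|w^+|,|w^-|)$.

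Choose an open ball $U_a$ about $a$ in which
$$|Sx-Sy-\mathcal L(x-y)|\le\tfrac12(\alpha_2-\alpha_1)|x-y|.$$
For $x,y\in U_a$, write $w=x-y$, $\tilde w=Sx-Sy$ and $\bar\alpha=(\alpha_1+\alpha_2)/2$. Then $|\tilde w^-|\le\bar\alpha|w|$. If $w\in\mathcal C$, then $|\tilde w^+|\ge\bar\alpha|w|$, so $\tilde w\in\mathcal C$. If $\tilde w\notin\mathcal C$, then $w\notin\mathcal C$ and $|\tilde w|\le e^{-49\lambda}|w|$.

Iterating backward, if $x_{-j},y_{-j}\in U_a$ for $0\le j\le n$, then
$$\|x-y\|\le C|P_a(x-y)|+Ce^{-48\lambda n}d_0(x,y).\tag{18}$$

Cover $\mathcal A$ by finitely many $U_a$. Choose $\delta>0$ so that every ball of radius $2\delta$ centred in $\mathcal A$ lies in one of them. Let $P$ consist of the corresponding $P_a$, together with enough functionals from $\mathcal T$ that $|P(x-y)|\ge c$ whenever $x,y\in\mathcal A$ and $\|x-y\|\ge\delta$. Finitely many suffice by compactness.

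It remains to treat $\|x-y\|<\delta$. Put $\bar\sigma=\sigma(x)+\sigma(y)$. By (16), estimate (18) applies for every $n\ge0$ with $Ce^{2\lambda n}\bar\sigma\le\delta$. The largest such $n$ gives (17). If $\bar\sigma=0$, let $n\to\infty$. If there is no such $n$, then $\bar\sigma\ge c$ and (17) is immediate. ∎

### 6.2. Verification of (M1)–(M3)

Apply (17) with $y=x_h$, where $0\le h\le1$. By (H2),
$$|P(x_h-x)|\le h|\dot P(x)|+C\int_0^h\|x_t-x\|\,dt.$$
Gronwall's inequality gives
$$\|x_h-x\|\le Ch\big(|\dot P(x)|+\sigma(x)^{24}\big).\tag{19}$$
Since $P(x_1-x)=\dot P(x)+O(\gamma(x))$, we also have $|\dot P|\le C\gamma\le C\sigma$.

By (19),
$$2\lambda\sigma\le|\dot\sigma|+\gamma\le|\dot\sigma|+C|\dot P|+C\sigma^{24}.$$
Hence $\sigma\le C(|\dot\sigma|+|\dot P|)$ on $\{\sigma\le\sigma_0\}$, for some $\sigma_0>0$.

The compact set $\{\sigma\ge\sigma_0\}$ contains no equilibrium. So there are finitely many functions $\int_0^\tau\ell(x_t)\,dt$, with $\ell\in E^*$ and $0<\tau\le1$, whose flow derivatives $\ell(x_\tau-x)$ have no common zero on it. These derivatives are bounded by $C\gamma$.

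Let $f$ consist of these functions, $P$ and $\sigma$. Then $v=|\dot f|$ satisfies $c\sigma\le v\le C\sigma$. Both $f$ and $\dot f$ are Lipschitz for the metric
$$d_1(x,y)=\|x-y\|+|\sigma(x)-\sigma(y)|\le Cd_0(x,y).$$

By (19), $d_1(x_h,x)\le C|h|\sigma(x)$ for $|h|\le1$. By (17) and the inequality $\sigma(y)\le\sigma(x)+|\Delta f|$,
$$d_1(x,y)\le C|\Delta f|+C\sigma(x)^{24}.$$
Since $|\Delta\dot f|\le Cd_1$, Gronwall's inequality for $f(x_t)-f(y_t)$, in both time directions, gives
$$d_1(x_t,y_t)\le Ce^{C|t|}\big(|\Delta f|+\sigma(x)^{24}\big).$$

For $L$ sufficiently large, define
$$d(x,y)=\sup_{t\in\mathbb R}e^{-L|t|}d_1(x_t,y_t).$$
Then $d_1\le d\le Cd_0$. So $d$ induces the norm topology, has finite upper box dimension, and makes $f$ and $\dot f$ Lipschitz. Condition (M1) holds by definition. Conditions (M2) and (M3) follow from the preceding estimates and $\sigma(x_t)\le e^{C|t|}\sigma(x)$.

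### 6.3. The differential equation

Theorem C gives a continuous map $F_0$ satisfying (1). In particular, $F_0$ is injective and its inverse is Lipschitz into $E$. By (1), the field $G_0=\dot F_0\circ F_0^{-1}$ is Lipschitz on $F_0(\mathcal A)$. Extend it coordinatewise to a globally Lipschitz field.

Put $F=(F_0,0)$ and $Y=F(\mathcal A)$, and let $G$ be the field of the system
$$\dot z=G_0(z),\qquad\dot u=\operatorname{dist}((z,u),Y).$$
The curves $F(x_t)$ solve this system.

Conversely, consider a solution bounded on $\mathbb R$. Its component $u$ is monotone, and $\int|u|\le\int\dot u<\infty$. So $u$ tends to $0$ at both ends, and therefore $u\equiv0$. The solution thus lies in $Y$. By uniqueness, it is one of the curves $F(x_t)$.

For the last assertion of Theorem A we follow [PRS]. Pad $F_0$ with zero coordinates so that $N\ge7$. A global attractor has trivial shape, so $Y=F_0(\mathcal A)\times\{0\}$ is cellular in $\mathbb R^N$ [RS, §§3–4]. For a cellular set in these dimensions, [PRS, Lemma 3.2] gives a proper $C^2$ function $W\ge0$ whose zero set and critical set both equal $Y$.

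Let $\chi$ be smooth, with $\chi(0)=1$ and $\chi=0$ on $[\delta/2,\infty)$. The field $\chi(W)G-\nabla W$ is locally Lipschitz and equals $G$ on $Y$. The compact set $\{W\le\delta\}$ absorbs bounded sets. For small $\delta$, it lies in any prescribed neighbourhood of $Y$. This proves Theorem A. ∎

### 6.4. Proof of Corollary B

For part 1, take $E=E^\alpha$. Invariance and backward uniqueness give a continuous flow on the compact set. By [H, §3.4], the semiflow is locally Lipschitz in the initial data, uniformly for $0\le t\le1$, and is jointly $C^1$ for $t>0$. Together with invariance, this gives (H1).

The derivative of the time-one map is bounded from $E^\alpha$ to $E^{\alpha'}$ for $\alpha<\alpha'<1$. It is therefore compact on $E^\alpha$, which gives (H3).

For (H2), fix $c$ with $A+c$ invertible, and take $\ell=\ell_0\circ(A+c)^{-1}$ with $\ell_0\in(E^0)^*$. These functionals separate points, and
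$$\dot\ell(u)=\ell_0\big(-A(A+c)^{-1}u+(A+c)^{-1}\mathcal R(u)\big)$$
is Lipschitz on the compact set.

For part 2, let $A$ be the viscosity times the Stokes operator, and take $\alpha=3/4$. In two dimensions, $D(A^{3/4})\subset L^\infty\cap H^1$. So the Navier–Stokes nonlinearity is a continuous quadratic map from $D(A^{3/4})$ to $L^2$. The global attractor is bounded in $D(A)$, hence compact in $D(A^{3/4})$, and backward uniqueness holds on it [T, Chapter III; R2, Chapter 12]. Part 1 applies. ∎
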